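# Stick breaking in the XY model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The random current of the classical XY model decomposes into oriented loops. In dimension three and higher, the loops whose length is proportional to the volume are conjectured to follow the Poisson–Dirichlet law with parameter one throughout the ordered phase. We prove this conjecture on the discrete torus, in every dimension $d\ge3$ and at every temperature. We also show that the macroscopic loops are spread uniformly over the torus, and that loops of intermediate length carry no mass. The proof uses the Poisson exploration of the current, in which removing a walk leaves an XY model with reduced local times. An exact identity shows that this reduced model is again perfectly ordered, with an order parameter lowered by the length of the walk.

**Contents.** 1. Introduction. *Part I:* 2. The Poissonian structure; 3. Diagrams. *Part II:* 4. Removing an open walk; 5. Removing a loop; 6. Proof of Theorem 2. *Part III:* 7. The pressure; 8. Proof of Theorem 1.

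## 1. Introduction

### 1.1. Main result

We study the XY model at inverse temperature $\beta\in(0,\infty)$ on the torus $\mathbb T_L=(\mathbb Z/L\mathbb Z)^d$, together with its *loop soup* (see Subsection 1.3 for definitions). Let $\lambda_1\ge\lambda_2\ge\cdots$ be the lengths of the loops divided by the number of vertices, padded with zeros. Two objects describe the limit of this sequence.

- **The Poisson–Dirichlet law.** $\mathrm{PD}(1)$ is the law of the decreasing rearrangement of $U_1,\,(1-U_1)U_2,\,(1-U_1)(1-U_2)U_3,\dots$, where the $U_i$ are independent and uniform in $[0,1]$.
- **The macroscopic mass.** Let $\langle\cdot\rangle^+$ be the state on $\mathbb Z^d$ with boundary spins equal to $1$, and let $e$ be a neighbour of $0$. Set
$$m(\beta):=\langle\sigma_0\rangle^+,\qquad \nu(\beta):=d\beta\,\langle\sigma_0\sigma_e\rangle^+ .$$
The second formula contains no complex conjugate.

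**Theorem 1.** *Let $d\ge3$ and $\beta\in(0,\infty)$. Then $\nu(\beta)>0$ if and only if $m(\beta)>0$. The following hold as $L\to\infty$ along the even integers.*

1. ***Poisson–Dirichlet law.*** *The sequence $(\lambda_i)_{i\ge1}$ converges in law, for the product topology, to $\nu(\beta)$ times a $\mathrm{PD}(1)$ sequence.*
2. ***No intermediate loops.*** *We have*
$$\lim_{K\to\infty}\lim_{L\to\infty}\mathbb E\sum_{i:\ \lambda_iL^d>K}\lambda_i=\nu(\beta).$$
3. ***Equidistribution.*** *Let $f:(\mathbb R/\mathbb Z)^d\to\mathbb R$ be continuous with mean zero. Let $\lambda_i(f)$ be $L^{-d}$ times the sum of $f(\cdot/L)$ over the midpoints of the steps of the $i$-th loop. Then $\mathbb E\sum_i\lambda_i(f)^2\to0$.*

The first statement follows from a criterion that involves no geometry. On a graph with vertex set $V$ and directed edge set $\vec E$, write $N:=|V|$ and $\phi:=\sqrt{\beta/2}\,\sigma$. Given a constant $c>0$, define
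$$M:=\frac{\sqrt c}{N}\sum_{x\in V}\phi_x,\qquad Q:=\frac1N\sum_{xy\in\vec E}\phi_x\phi_y .\tag{1}$$

**Theorem 2.** *Fix $\beta,c,\nu>0$, and consider a sequence of finite simple graphs of uniformly bounded degree with $N\to\infty$. Suppose that the XY models on these graphs satisfy*
$$\big\langle|Q-M^2|^2+(|M|^2-\nu)^2\big\rangle\to0 .\tag{2}$$
*Then $(\lambda_i)_{i\geq1}$ converges in law to $\nu$ times a $\mathrm{PD}(1)$ sequence.*

Subsection 1.2 reviews earlier work, and Subsection 1.3 defines the models. Subsection 1.4 lists the results that we use without proof. Subsection 1.5 outlines the argument.

### 1.2. Background and historical context

Loop representations of spin systems go back to Symanzik [Sym69] and to Brydges, Fröhlich, and Spencer [BFS82]. In these representations, long-range order is expected to appear through loops that occupy a positive fraction of the volume.

The lengths of such loops are predicted to follow a Poisson–Dirichlet law, whose parameter depends only on the weight given to each loop. The prediction was formulated for quantum spin systems by Goldschmidt, Ueltschi, and Windridge [GUW11], and for lattice permutations by Grosskinsky, Lovisolo, and Ueltschi [GLU12]. Nahum, Chalker, Serna, Ortuño, and Somoza [NCSOS13] derived it from a sigma model for general loop soups. The parameter predicted for the XY model is one.

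Rigorous results were first obtained in mean-field and exactly solvable settings. Schramm [Sch05] treated random transpositions on the complete graph. Björnberg, Kotowski, Lees, and Miłoś [BKLM19] extended this to the model with reversals. Betz and Ueltschi [BeU11] treated annealed spatial permutations, which include the ideal Bose gas. For interacting lattice models, Quitmann and Taggi [QT23] proved that macroscopic loops exist at low temperature in the spin $O(N)$ model and related systems. Their result does not identify the law of the lengths.

The closest predecessor of this article is the work of Benassi and Ueltschi [BU20]. They conjectured Poisson–Dirichlet statistics for a class of *random wire models* on $\mathbb Z^d$. One of these is the loop soup studied here, with orientations forgotten. For that model they proved that the probability that distant points fall into loops in groups of even size takes the predicted value. Their proof uses Pfister's description of the Gibbs states [Pfi82].

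In terms of lengths, this kind of information corresponds to the generating function $\mathbb E\prod_i\cosh(h\lambda_i)$, which is a spin expectation (see also [BFU20]). This function fixes one combination of moments at each even order. In particular, it gives no direct access to $\mathbb E\sum_i\lambda_i^3$. Theorem 1 determines the whole law. To our knowledge, it is the first proof of the conjecture for an interacting short-range spin model on $\mathbb Z^d$.

Our starting point is the Poisson framework of Lammers [Lam23], developed for the planar BKT transition and related to the loop representation of van Engelenburg and Lis [EL23]. In that framework each vertex carries a local time, and a walk is explored by using up these times. What remains unexplored is again an XY model. We apply this Markov property to walks whose length is proportional to the volume.

### 1.3. Definitions of the models

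**The XY model.** Let $(V,E)$ be a finite simple graph, and let $T:V\to[0,\infty)$ be a *local time function*. For $\sigma\in(\mathbb S^1)^V$ set $\phi_x:=\sqrt{T_x}\,\sigma_x$. Define
$$\langle F\rangle_T:=\frac1{Z_T}\int F(\phi)\exp\Big(\sum_{xy\in\vec E}\phi_x\bar\phi_y\Big)\,d\sigma ,$$
where $d\sigma$ is the Haar probability measure and $Z_T$ is the normalising constant. We set $Z_T:=0$ if $T$ has a negative coordinate. The XY model at inverse temperature $\beta$ is the case $T\equiv\beta/2$. The observables $M$ and $Q$ are defined by (1) for every $T$.

**The loop soup.** A current $\mathbf n:\vec E\to\mathbb Z_{\ge0}$ is *sourceless* if inflow equals outflow at each vertex. Expanding the exponential gives
$$Z_T=\sum_{\mathbf n\text{ sourceless}}\ \prod_{xy\in\vec E}\frac{T_x^{\mathbf n_{xy}}}{\mathbf n_{xy}!}.\tag{3}$$
Sample $\mathbf n$ with probability proportional to its term in (3), and draw $\mathbf n_{xy}$ distinguishable *links* from $x$ to $y$. At each vertex, independently choose a uniform bijection from the arriving links to the departing links. Following these bijections partitions the links into oriented *loops*. The length of a loop is its number of links. We write $\mathbb E$ for the expectation when $T\equiv\beta/2$.

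### 1.4. External ingredients

Theorem 2 uses only the first of the following results. Write $\sigma_x=e^{i\theta_x}$. A field $h$ adds $h\sum_x\cos\theta_x$ to the exponent. Let $p_L(\beta,h)$ be $L^{-d}$ times the logarithm of the partition function on $\mathbb T_L$. Its limit $p(\beta,h)$ is convex.

**(E1) Poisson–Dirichlet moments** [ABT03]. If $(\lambda_i)$ is $\nu$ times a $\mathrm{PD}(1)$ sequence and $F\geq0$, then
$$\mathbb E\sum_{i_1,\dots,i_r\text{ distinct}}F(\lambda_{i_1},\dots,\lambda_{i_r})=\int_{s_1+\dots+s_r\le\nu}F(s)\prod_{j=1}^r\frac{ds_j}{s_j}.$$

**(E2) Ginibre's inequality** [Gin70]. For $a\in\mathbb Z^V$, the expectation $\langle\cos(a\cdot\theta)\rangle$ is nondecreasing in each coupling constant and each field, as long as these are nonnegative.

**(E3) The Lee–Yang theorem** [DN75, LS81]. The partition function does not vanish for $\operatorname{Re}h>0$.

**(E4) The infrared bound** [FSS76]. For even $L$, $h=0$, and each nonzero momentum $k\in(-\pi,\pi]^d$ of $\mathbb T_L$, we have $L^{-d}\langle|\sum_xe^{ik\cdot x}\sigma_x|^2\rangle\le C/(\beta|k|^2)$.

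**(E5) Gibbs states** [BFL77, MMP78, Pfi82, FP83]. The state $\langle\cdot\rangle^+$ is extremal and invariant under the lattice symmetries, and $m(\beta)$ is the right derivative of $p(\beta,\cdot)$ at $0$. If $m(\beta)=0$, then $\langle\cdot\rangle^+$ is the only translation-invariant Gibbs state. If $p(\cdot,0)$ is differentiable at $\beta$, then every translation-invariant Gibbs state is a mixture of rotations of $\langle\cdot\rangle^+$.

### 1.5. Innovations and proof overview

**Part I (Sections 2–3).** We recall the Poisson exploration and write low moments of $M$ and $Q$ as weights of walks. A factor $M$ is a free endpoint of a walk, and a factor $Q$ marks a step on a walk or a loop. A spin correlation is a sum over all ways of joining these points. The difficulty is to separate the terms of this sum.

**Part II (Sections 4–6).** Call a model *coherent at level $R$* if $Q\approx M^2$ and $|M|^2\approx R$. Stick breaking follows from two observations.

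1. **Removing an open walk preserves coherence.** If the walk has length $xN$, the new level is $R-x$. The reduced model is random and inhomogeneous, so reflection positivity and translation invariance are both lost. We use an exact identity instead (Lemma 4.1). Two diagrams in the mean squared error cannot be computed individually, but they occur in exactly the combination given by one spin correlation.
2. **A loop can be opened.** After one arc of a loop has been removed, the rest of the loop lives in a coherent model. There we may replace a mark $Q$ by two free endpoints $M^2$. This turns the loop into an open walk.

Together these show that removing a loop also preserves coherence, so the procedure can be repeated.

**Part III (Sections 7–8).** We verify (2) on the torus. For all but countably many $\beta$, this follows from (E4) and (E5). Section 7 removes the exceptional set with the help of the Lee–Yang theorem.

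# Part I. The Poisson framework

Throughout Parts I and II, degrees are at most $D$ and local time functions satisfy $T\le\beta/2$. Constants may depend on $D$, $\beta$, and $c$, but not on the graph or on $T$. In particular, $M$ and $Q$ are uniformly bounded.

## 2. The Poissonian structure

### 2.1. Walks

A *walk* is a sequence $\gamma=((v_1,t_1),\dots,(v_n,t_n))$ with $n\ge1$, in which consecutive vertices are neighbours and all $t_i>0$. It is *closed* if $v_n$ is a neighbour of $v_1$. We write
$$|\gamma|:=n,\qquad x(\gamma):=n/N,\qquad T-\gamma:=T-\sum_it_i1_{v_i}.$$
The measure $d\gamma$ is the counting measure on vertex sequences times the Lebesgue measure on the times. The weight of a family of walks is
$$z_T(\gamma_1,\dots,\gamma_k):=Z_{T-\gamma_1-\dots-\gamma_k}/Z_T .$$
It lies in $[0,1]$ by (3). It depends only on the total time spent at each vertex, so walks may be reordered, reversed, and concatenated along an edge without changing it. It also satisfies the Markov property
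$$z_T(\gamma,\gamma')=z_T(\gamma)\,z_{T-\gamma}(\gamma').\tag{4}$$

### 2.2. Exploration of spin correlations

The next lemma is the expansion of [BFS82], in the form obtained in [Lam23] for two points.

**Lemma 2.1** (Exploration). *For all vertices $x_1,\dots,x_k,y_1,\dots,y_k$,*
$$\Big\langle\prod_{i=1}^k\phi_{x_i}\bar\phi_{y_i}\Big\rangle_T=\sum_{\pi\in S_k}\int z_T(\gamma_1,\dots,\gamma_k)\,d\gamma_1\cdots d\gamma_k ,$$
*where $\gamma_i$ ranges over the walks from $y_i$ to $x_{\pi(i)}$.*

*Proof.* Let $A_s$ denote the average over the circle $|\phi|^2=s$. For every entire function $P$ of $(\phi,\bar\phi)$,
$$A_s[\bar\phi P]=\int_0^sA_{s-t}[\partial_\phi P]\,dt .\tag{5}$$
Indeed, both sides equal $s^{j+1}$ for $P=\phi^{j+1}\bar\phi^j$, and both vanish for all other monomials. In Poisson terms, $j+1$ departures have times in $[0,s]$, and (5) exposes the latest one.

Apply (5) to the factor $\bar\phi_{y_1}$ in the unnormalised expectation. If the derivative acts on some $\phi_{x_j}$, the walk stops. If it acts on the exponential, it creates a factor $\bar\phi_y$ at a neighbour $y$, and we apply (5) again there. The total time used is at most $\beta N/2$. The remainder after $n$ steps is therefore $O((D\beta N/2)^n/n!)$, which tends to zero.

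This produces the walk $\gamma_1$. We then repeat the procedure at $y_2$ with local times $T-\gamma_1$, and so on. ∎

### 2.3. Exploration of loops

**Lemma 2.2** (Loop weights). *For $T\equiv\beta/2$ and any nonnegative function $F$ of $r$ vertex sequences,*
$$\mathbb E\sum_{(e_1,\dots,e_r)}F(\omega_1,\dots,\omega_r)=\int_{\text{closed}}z_T(\gamma_1,\dots,\gamma_r)\,F(\gamma_1,\dots,\gamma_r)\,d\gamma_1\cdots d\gamma_r .$$
*The sum runs over tuples of links lying on distinct loops, and $\omega_s$ lists the vertices of the loop through $e_s$, starting at the head of $e_s$.*

*Proof.* Fix closed vertex sequences $\omega_1,\dots,\omega_r$. Suppose that together they traverse $xy$ exactly $a_{xy}$ times, closing steps included, and visit $x$ exactly $j_x$ times. Write the current as $\mathbf n+a$. Then $\mathbf n$ is sourceless; let $k_x$ be its outflow at $x$.

There are $\prod(\mathbf n_{xy}+a_{xy})!/\mathbf n_{xy}!$ ways to assign distinct links to the steps of the $\omega_s$. Each assignment is realised by the bijections with probability $\prod_xk_x!/(k_x+j_x)!$. The expected number of tuples producing $\omega_1,\dots,\omega_r$ is thus
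$$\frac1{Z_T}\sum_{\mathbf n\text{ sourceless}}\ \prod_{xy}\frac1{\mathbf n_{xy}!}\prod_x\frac{k_x!\,T_x^{k_x+j_x}}{(k_x+j_x)!}.$$
The factor at $x$ is the integral of $(T_x-t_1-\dots-t_{j_x})^{k_x}$ over positive times with sum at most $T_x$. By (3), the display equals the integral of $z_T$ over the times of the walks. ∎

## 3. Diagrams

### 3.1. Two measures on walks

For a function $F$ of a walk, define
$$\mathsf O_T[F]:=\frac c{N^2}\int z_T(\gamma)F(\gamma)\,d\gamma,\qquad \mathsf L_T[F]:=\frac1N\int_{\text{closed}}z_T(\gamma)\,x(\gamma)F(\gamma)\,d\gamma .$$
The first integral runs over all walks, which we call *open* in this context. We write $x$ for $x(\gamma)$ under $\mathsf O$, and $\lambda$ for $x(\gamma)$ under $\mathsf L$.

Products such as $\mathsf O^2$, $\mathsf O\mathsf L$, and $\mathsf L^r$ denote the corresponding integrals over several walks, with their joint weight $z_T$. By (4), they can be computed one walk at a time, in any order. A bracket $\langle\cdot\rangle$ inside such an integral refers to the local times left after removing the walks. We usually omit the subscript $T$.

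Lemma 2.2 gives, for $T\equiv\beta/2$,
$$\mathsf L^r[F(\lambda_1,\dots,\lambda_r)]=\mathbb E\sum_{i_1,\dots,i_r\text{ distinct}}\lambda_{i_1}^2\cdots\lambda_{i_r}^2\,F(\lambda_{i_1},\dots,\lambda_{i_r}).\tag{6}$$

**Lemma 3.1** (Bounded moments). *For each $j\ge0$, the quantities $\mathsf O[x^j]$ and $N^{-1}\int_{\text{closed}}z_T\,x^j\,d\gamma$ are bounded uniformly in the graph and in $T$.*

*Proof.* For $j=0$ they equal $\langle|M|^2\rangle$ and $N^{-1}\sum_{xy\in\vec E}\langle\phi_x\bar\phi_y\rangle$, by Lemma 2.1. The walks with $n$ vertices have total weight at most $ND^n(\beta N/2)^n/n!$. For a large constant $C$, this is at most $e^{-n}$ whenever $n\ge CN$. ∎

By (4), the same bounds hold for any fixed number of walks.

### 3.2. Moments of $M$ and $Q$

We write $\doteq$ for equality up to an error $O(1/N)$, uniformly in $T$.

**Lemma 3.2** (Diagram identities). *We have*
$$\langle|M|^{2n}\rangle=n!\,\mathsf O^n[1],\tag{7}$$
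$$\langle Q\bar M^2\rangle\doteq2\,\mathsf O[x],\qquad \langle Q\bar M^2|M|^2\rangle\doteq6\,\mathsf O^2[x_1],\tag{8}$$
$$\langle|Q|^2\rangle\doteq2\,\mathsf L[1],\tag{9}$$
$$\langle|Q|^2|M|^2\rangle\doteq2\,\mathsf O\mathsf L[1]+2\,\mathsf O[x^2],\tag{10}$$
$$\langle|Q|^4\rangle\doteq8\,\mathsf L^2[1]+\tfrac83\,\mathsf L[\lambda^2].\tag{11}$$

*Proof.* Expand each expectation by Lemma 2.1. Each factor $Q$ or $\bar Q$ contributes two walk endpoints joined by an edge. Concatenate the two walks along that edge, reversing walks where necessary. The result is an open or closed walk with a marked step.

A walk $\gamma$ can be cut into $j+1$ nonempty consecutive pieces in $\binom{|\gamma|-1}{j}$ ways. Summing over $j$ marks in a given order, each with its factor $1/N$, therefore produces $x^j/j!$ up to an error that Lemma 3.1 controls. On a loop, one mark serves as the starting point.

It remains to sort the permutations.

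- In (7), each of the $n!$ permutations gives $n$ open walks.
- In (8), each of the $2$, respectively $6$, permutations gives one open walk with one mark, accompanied in the second identity by an unmarked open walk.
- In (9), each of the $2$ permutations gives a loop with two marks, of weight $\mathsf L[1]$.
- In (10), two of the $6$ permutations join $M$ to $\bar M$, and each gives $\mathsf O\mathsf L[1]$. The other four give an open walk with two marks, of weight $\mathsf O[x^2/2]$.
- In (11), eight of the $24$ permutations give two loops with two marks each. The other sixteen give one loop with four marks, of weight $\mathsf L[\lambda^2/6]$. ∎

# Part II. Breaking the stick

## 4. Removing an open walk

### 4.1. The defect identity

For $R\in\mathbb R$, define the *defect*
$$\delta(T,R):=\big\langle|Q-M^2|^2+2(|M|^2-R)^2\big\rangle_T .$$

**Lemma 4.1** (Defect identity). *Uniformly in $T$ and $R$,*
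$$\mathsf O_T\big[\delta(T-\gamma,R-x)\big]=\big\langle|Q\bar M-RM|^2+|M|^2(|M|^2-R)^2\big\rangle_T+O\Big(\frac{1+|R|}N\Big).$$
*In particular, the left side is at most $C\delta(T,R)+C(1+|R|)/N$.*

*Proof.* Correlations are real, so
$$\delta(T-\gamma,R-x)=\langle|Q|^2\rangle-2\langle Q\bar M^2\rangle+3\langle|M|^4\rangle-4(R-x)\langle|M|^2\rangle+2(R-x)^2.\tag{12}$$
We integrate term by term. In each line below, we apply Lemma 3.2 first to $T-\gamma$ and then to $T$. The first line is the essential one:
$$\mathsf O\big[\langle|Q|^2\rangle+2x^2\big]\doteq2\,\mathsf O\mathsf L[1]+2\,\mathsf O[x^2]\doteq\langle|Q|^2|M|^2\rangle .$$
The other terms are
$$\begin{aligned}
\mathsf O\big[-2\langle Q\bar M^2\rangle+4x\langle|M|^2\rangle\big]&\doteq-4\,\mathsf O^2[x_2]+4\,\mathsf O^2[x_1]=0,\\
\mathsf O\big[3\langle|M|^4\rangle\big]&=6\,\mathsf O^3[1]=\langle|M|^6\rangle,\\
\mathsf O\big[4\langle|M|^2\rangle+4x\big]&\doteq2\langle|M|^4\rangle+2\langle Q\bar M^2\rangle,\\
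\mathsf O[2]&=2\langle|M|^2\rangle .
\end{aligned}$$
The last two lines enter with factors $-R$ and $R^2$. The total is
$$\big\langle|Q|^2|M|^2-2R\,Q\bar M^2+R^2|M|^2\big\rangle+\big\langle|M|^6-2R|M|^4+R^2|M|^2\big\rangle ,$$
which is the claimed expression. For the final bound, write $Q\bar M-RM=(Q-M^2)\bar M+(|M|^2-R)M$ and use that $M$ is bounded. ∎

### 4.2. Coherent ensembles

Fix a sequence of graphs as in Theorem 2. All limits in the rest of Part II are taken along this sequence.

**Definition 4.2.** An *ensemble* $\pi$ consists of a finite measure on pairs $(T,R)$ for each graph, such that $\int(1+|R|)^j\,d\pi$ stays bounded for every $j$. It is *coherent* if $\int\delta(T,R)\,d\pi\to0$. For functions $X,Y$ of $(T,R)$, we write $X\approx Y$ on $\pi$ if $\int|X-Y|\,d\pi\to0$.

Given $\pi$, let $\mathsf O\pi$ be the image of $\pi(dT,dR)\,\mathsf O_T(d\gamma)$ under the map to $(T-\gamma,R-x(\gamma))$. Define $\mathsf L\pi$ in the same way. Both are ensembles by Lemma 3.1.

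Every function that we consider is bounded by a polynomial in $|R|$. The Cauchy–Schwarz inequality and Lemma 3.1 then give three rules, which we use without further comment.

- The relation $\approx$ survives multiplication by a polynomial in $R$.
- If $X\approx Y$ on $\mathsf O\pi$, then $\mathsf O[x^jX]\approx\mathsf O[x^jY]$ on $\pi$. The same holds for $\mathsf L$.
- On a coherent ensemble, $\langle|Q|^{2a}(Q\bar M^2)^b|M|^{2n}\rangle\approx R^{2a+2b+n}$.

### 4.3. The length of an open walk

**Proposition 4.3.** *Let $\pi$ be coherent. Then $\mathsf O\pi$ is coherent, and for every polynomial $f$,*
$$\mathsf O[f(x)]\approx\int_0^Rf(x)\,dx\qquad\text{on }\pi .$$

*Proof.* Coherence of $\mathsf O\pi$ follows from Lemma 4.1. This coherence and (7) give, for every $n\ge0$,
$$\mathsf O[(R-x)^n]\approx\mathsf O\big[\langle|M|^{2n}\rangle\big]=n!\,\mathsf O^{n+1}[1]=\frac{\langle|M|^{2n+2}\rangle}{n+1}\approx\frac{R^{n+1}}{n+1}.$$
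Now expand $f(x)$ in powers of $R-x$. ∎

## 5. Removing a loop

### 5.1. The length of a loop

**Proposition 5.1.** *Let $\pi$ be coherent. For every polynomial $f$,*
$$\mathsf L[f(\lambda)]\approx\int_0^R\lambda f(\lambda)\,d\lambda\qquad\text{on }\pi .$$

*Proof.* For $f=1$, equation (9) gives $\mathsf L[1]\approx R^2/2$. For the higher powers, fix $j\ge0$. We cut a closed walk and an open walk into three pieces each, and compare the results.

A walk with $n$ vertices can be cut into three nonempty consecutive pieces in $n-s-1$ ways if one specified piece must have $s$ vertices. Define
$$A:=N^{-j-2}\sum_{s=1}^{n-2}(n-s-1)s^j=\frac{(n/N)^{j+2}}{(j+1)(j+2)}+O\Big(\frac{(1+n/N)^{j+1}}N\Big),$$
viewed as a function of the walk. For a walk $\gamma$ from $a$ to $b$, define also the bounded observable
$$H_\gamma:=\sum_{a'\sim a}\sum_{b'\sim b}\phi_{a'}\phi_{b'} .$$

*Closed walks.* Let the specified piece $\gamma$ be the first one, and suppose that it runs from $a$ to $b$. The second piece starts at a neighbour of $b$. The third piece ends at a neighbour of $a$, and these two pieces are joined by an arbitrary edge. By Lemma 2.1, their total weight in the local times $T-\gamma$ is $\frac N2\langle H_\gamma\bar Q\rangle_{T-\gamma}$. Therefore
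$$\frac1N\int_{\text{closed}}z_T\,A=\frac1{2c}\,\mathsf O\big[x^j\langle H_\gamma\bar Q\rangle\big].$$

*Open walks.* Let the specified piece $\gamma$ be the middle one. The other two pieces run from neighbours of $a$ and of $b$ to arbitrary vertices. Their total weight is $\frac{N^2}{2c}\langle H_\gamma\bar M^2\rangle_{T-\gamma}$. Therefore
$$\mathsf O[A]=\frac1{2c}\,\mathsf O\big[x^j\langle H_\gamma\bar M^2\rangle\big].$$

The two right sides differ by at most $C\,\mathsf O[x^j\delta(T-\gamma,R-x)^{1/2}]$. This is $\approx0$ because $\mathsf O\pi$ is coherent. Comparing the left sides and applying Proposition 4.3 yields
$$\mathsf L[\lambda^{j+1}]\approx\mathsf O[x^{j+2}]\approx\int_0^R\lambda^{j+2}\,d\lambda .\qquad∎$$

### 5.2. The model left behind by a loop

**Proposition 5.2.** *If $\pi$ is coherent, then so is $\mathsf L\pi$.*

*Proof.* We integrate (12), with $\lambda$ in place of $x$, against $\mathsf L$. Set
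$$J:=\int_0^R\lambda(R-\lambda)^2\,d\lambda=R^4/12 .$$
Proposition 5.1 gives $\mathsf L[(R-\lambda)^2]\approx J$.

The next three terms involve one loop and one or two open walks. We remove the open walks first, using Proposition 4.3, and then the loop, using Proposition 5.1:
$$\begin{aligned}
\mathsf L\big[(R-\lambda)\langle|M|^2\rangle\big]&=\mathsf O\mathsf L[R-\lambda]\approx\int_0^R\!\!\int_0^{R-x}\lambda(R-\lambda)\,d\lambda\,dx=J,\\
\mathsf L\big[\langle Q\bar M^2\rangle\big]&\doteq2\,\mathsf O\mathsf L[x]\approx\int_0^Rx(R-x)^2\,dx=J,\\
\mathsf L\big[\langle|M|^4\rangle\big]&=2\,\mathsf O^2\mathsf L[1]\approx\int_0^R\!\!\int_0^{R-x_1}(R-x_1-x_2)^2\,dx_2\,dx_1=J.
\end{aligned}$$

The remaining term involves two loops, so this procedure does not yet apply to it. It is, however, the only unknown term in (11):
$$\mathsf L\big[\langle|Q|^2\rangle\big]\doteq2\,\mathsf L^2[1]\doteq\tfrac14\langle|Q|^4\rangle-\tfrac23\,\mathsf L[\lambda^2]\approx\tfrac14R^4-\tfrac16R^4=J.$$
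Hence $\mathsf L[\delta(T-\gamma,R-\lambda)]\approx(1-2+3-4+2)J=0$. ∎

## 6. Proof of Theorem 2

Let $\pi$ be the point mass at $(T\equiv\beta/2,\ R=\nu)$. It is coherent by (2). By Proposition 5.2, each of $\mathsf L\pi,\mathsf L^2\pi,\dots$ is coherent.

Apply Proposition 5.1 to one loop at a time, starting with the last. Together with (6), this gives, for all integers $a_1,\dots,a_r\ge2$,
$$\mathbb E\sum_{i_1,\dots,i_r\text{ distinct}}\ \prod_{j=1}^r\lambda_{i_j}^{a_j}\ \longrightarrow\ \int_{s_1+\dots+s_r\le\nu}\ \prod_{j=1}^rs_j^{a_j-1}\,ds_j .$$
By (E1), the limit is the corresponding moment of $\nu$ times a $\mathrm{PD}(1)$ sequence. Products of the power sums $\sum_i\lambda_i^a$, with $a\geq2$, are linear combinations of such sums over distinct indices. All joint moments of these power sums therefore converge to the predicted values.

Lemmas 2.2 and 3.1 show that $\sum_i\lambda_i$ has bounded moments. The nonnegative decreasing sequences with sum at most $C$ form a compact set in the product topology. The power sums with $a\ge2$ are continuous on this set, because $\lambda_i\le C/i$.

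Thus the laws are tight, and every limit point has the predicted joint moments. These are the moments of bounded variables, so they determine the joint law of the power sums. Finally, the power sums determine the sequence. ∎

# Part III. The torus

## 7. The pressure

This section proves the following statement, which allows us to use (E5) at every temperature. For the Ising model, the analogous statement is due to Bodineau [Bod06] and Raoufi [Rao20]. We include a proof because we know of no published one for the XY model. It uses the duplicate variables of Ginibre [Gin70], in the manner of [Leb77, BFL77, MMP78].

**Proposition 7.1.** *If $m(\beta)>0$, then $p(\cdot,0)$ is differentiable at $\beta$.*

On $\mathbb T_L$ with field $h>0$, write
$$m_L(\beta,h):=\langle\cos\theta_0\rangle,\qquad u_L(\beta,h):=\langle\cos(\theta_0-\theta_e)\rangle .$$
Then $\partial_hp_L=m_L$ and $\partial_\beta p_L=d\,u_L$.

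### 7.1. Duplicate variables

Let $\theta$ and $\theta'$ be independent, with inverse temperatures $\beta\ge\beta'$ and the same field $h$. Denote their joint expectation by $\mathbf E$. Substitute $\theta=\alpha-\zeta$ and $\theta'=\alpha+\zeta$; this map preserves the Haar measure. Writing $\nabla$ for the difference along an edge, the exponent becomes
$$\sum_{\text{edges}}\big[(\beta+\beta')\cos\nabla\alpha\cos\nabla\zeta+(\beta-\beta')\sin\nabla\alpha\sin\nabla\zeta\big]+2h\sum_x\cos\alpha_x\cos\zeta_x .\tag{13}$$
Expanding the exponential shows that $(f,g)\mapsto\mathbf E[f(\alpha)g(\zeta)]$ is a positive semidefinite form on real functions. For $a,b\in\mathbb Z^V$ we have
$$2\sin((a+b)\cdot\alpha)\,\sin((a-b)\cdot\zeta)=\cos(a\cdot\theta+b\cdot\theta')-\cos(a\cdot\theta'+b\cdot\theta).\tag{14}$$

**Lemma 7.2.**

1. *Let $m,u$ and $m',u'$ be the values of $m_L,u_L$ at $(\beta,h)$ and $(\beta',h)$. Then $|um'-u'm|^2\le2(m-m')$.*
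2. *We have $m_L\,\partial_\beta m_L\le2d\,\partial_hm_L$.*

*Proof.* Fix an edge $xy$, and take $a=1_x-1_y$ and $b=1_y$ in (14). Sine terms vanish in expectation, by the symmetry $\theta\mapsto-\theta$ of each copy. Hence
$$um'-u'm=2\,\mathbf E[\sin\alpha_x\sin(\zeta_x-2\zeta_y)].$$
Equation (14) with $b=0$ also gives $2\,\mathbf E[\sin\alpha_x\sin\zeta_x]=m-m'$. The first statement now follows from the Cauchy–Schwarz inequality for the form above.

For the second, take $\beta'=\beta$ and condition on all $|\cos\alpha_v|$ and $|\cos\zeta_v|$. Under the Haar measure, the signs of the sines and cosines are independent and fair. The exponent (13) is a nonnegative combination of products of these signs. So every monomial in the sines and cosines has nonnegative conditional expectation.

Put $s_v:=\cos\theta_v$ and $P_v:=\sin\alpha_v\sin\zeta_v$, so that $s_v-s_v'=2P_v$. Multiply (14) by $s_0-s_0'$ and take expectations:
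$$\begin{aligned}
m\operatorname{Cov}\big(s_0,\cos(\theta_x-\theta_y)\big)-u\operatorname{Cov}(s_0,s_y)&=2\,\mathbf E[P_0P_x\cos2\zeta_y]-2\,\mathbf E[P_0\sin\alpha_x\cos\zeta_x\sin2\zeta_y]\\
&\le2\,\mathbf E[P_0P_x]=\operatorname{Cov}(s_0,s_x).
\end{aligned}$$
For the inequality, note that $\cos2\zeta_y$ is determined by the conditioning and is at most $1$, and that $\sin2\zeta_y=2\sin\zeta_y\cos\zeta_y$. Since $u\le1$ and $\operatorname{Cov}(s_0,s_y)\ge0$, summing over the edges gives the claim. ∎

### 7.2. Proof of Proposition 7.1

The partition function is an even entire function of $h$ of exponential type. By (E3), it is a constant times a product $\prod_j(1+h^2/y_j^2)$ with real $y_j$. So $m_L(\beta,\cdot)$ is holomorphic with positive real part on $\{\operatorname{Re}h>0\}$, and it is at most $1$ on the positive axis. By convexity and Vitali's theorem, it converges there to a holomorphic function $m(\beta,\cdot)=\partial_hp(\beta,\cdot)$.

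Write $m_*:=m(\beta)>0$ and $t_0:=4d/m_*$. Let $d\,u_-\le d\,u_+$ be the one-sided derivatives of $p(\cdot,0)$ at $\beta$.

*Step 1: for each $t\ge t_0$, we have $m(\beta\pm\varepsilon,\varepsilon t)\to m_*$ as $\varepsilon\downarrow0$.* Fix $h>0$ and let $g(\varepsilon):=m_L(\beta-\varepsilon,h+\varepsilon t)$. By Lemma 7.2,
$$g'\ge(t-2d/g)\,\partial_hm_L ,$$
which is nonnegative whenever $g\ge m_*/2$. For large $L$ we have $g(0)>m_*/2$, so $g$ is nondecreasing. Sending $L\to\infty$ and then $h\downarrow0$ gives $m(\beta-\varepsilon,\varepsilon t)\ge m_*$.

For the upper bound, fix $h>0$. For small $\varepsilon$, (E2) and convexity give
$$m(\beta-\varepsilon,\varepsilon t)\le m(\beta+\varepsilon,\varepsilon t)\le\frac{p(\beta+\varepsilon,2h)-p(\beta+\varepsilon,h)}h .$$
The right side tends to $m_*$ when $\varepsilon\downarrow0$ and then $h\downarrow0$.

*Step 2: analytic continuation in $t$.* The functions $t\mapsto m(\beta-\varepsilon,\varepsilon t)$ form a normal family on $\{\operatorname{Re}t>0\}$. By Step 1 and Vitali's theorem, they converge to $m_*$ for every $t>0$. Set $h:=\varepsilon t_0$ and integrate over $t\in(0,t_0)$:
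$$p(\beta-\varepsilon,h)-p(\beta-\varepsilon,0)=hm_*+o(\varepsilon).$$
We also have $p(\beta,h)-p(\beta,0)=hm_*+o(\varepsilon)$. Subtracting gives
$$p(\beta,h)-p(\beta-\varepsilon,h)=\varepsilon d\,u_-+o(\varepsilon).$$
By convexity, $\limsup_Lu_L(\beta-\varepsilon,h)\le u_-+o(1)$.

*Step 3: comparison of the two sides.* By (E2) and convexity, $\liminf_Lu_L(\beta+\varepsilon,h)\ge u_+$. Apply the first part of Lemma 7.2 at $\beta+\varepsilon$ and $\beta-\varepsilon$. In its notation,
$$m'(u-u')\le\sqrt{2(m-m')}+(m-m').$$
Send $L\to\infty$ and then $\varepsilon\downarrow0$. By Step 1, both $m$ and $m'$ tend to $m_*>0$. Hence $u_+\le u_-$. ∎

## 8. Proof of Theorem 1

Write $m=m(\beta)$ and $\nu=\nu(\beta)$. Every local limit of the torus measures is a translation-invariant Gibbs state. By (E5) and Proposition 7.1, it is a mixture of rotations of $\langle\cdot\rangle^+$. Therefore
$$\langle F\rangle_{\mathbb T_L}\to\langle F\rangle^+\quad\text{for every continuous, local, rotation-invariant }F.\tag{15}$$

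### 8.1. Positivity of the mass

If $m=0$, then $\langle\cdot\rangle^+$ is rotation invariant by (E5), so $\nu=0$.

For the converse, take two identical copies of the model in a box with boundary spins $1$. The form of Subsection 7.1 is again positive semidefinite. Applying the Cauchy–Schwarz inequality to $\cos(\alpha_0+\alpha_e)$ and $\cos(\zeta_0-\zeta_e)$ gives
$$\langle\cos\theta_0\rangle^2\langle\cos\theta_e\rangle^2\le\langle\cos(\theta_0+\theta_e)\rangle\,\langle\cos(\theta_0-\theta_e)\rangle .$$
Letting the box grow, we obtain $\nu\ge d\beta m^4$.

### 8.2. The Poisson–Dirichlet law

Suppose that $m>0$, and choose $c:=2\nu/(\beta m^2)$. Define $M_x^K$ and $Q_x^K$ as in (1), but averaging only over vertices, or tails of edges, in the box $x+[0,K)^d$.

Under $\langle\cdot\rangle^+$, the ergodic theorem gives $M^K_0\to\sqrt\nu$ and $Q_0^K\to\nu$ as $K\to\infty$. By (15),
$$\lim_{K\to\infty}\lim_{L\to\infty}\big\langle|Q^K_0-(M^K_0)^2|^2+(|M_0^K|^2-\nu)^2\big\rangle=0 .$$
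Let $\chi_K$ be the Fourier transform of the uniform probability measure on the box. The infrared bound gives
$$\limsup_{L\to\infty}\big\langle|M^K_0-M|^2\big\rangle\le C\int_{[-\pi,\pi]^d}\frac{|\chi_K(k)|^2}{|k|^2}\,dk .$$
Since $d\ge3$, this tends to zero as $K\to\infty$ by dominated convergence. We conclude that $\langle(|M|^2-\nu)^2\rangle\to0$ and that
$$\lim_{K\to\infty}\limsup_{L\to\infty}\big\langle|Q_x^K-M^2|^2\big\rangle=0\quad\text{uniformly in }x.\tag{16}$$
As $Q$ is the average of the $Q^K_x$, condition (2) holds. Theorem 2 now gives the first statement.

If $m=0$, the same argument gives (16) with $M$ replaced by $0$. Then $\mathbb E\sum_i\lambda_i^2\to0$ by (6) and (9), which is the first statement in this case.

### 8.3. Equidistribution

Let $Q_f$ be defined like $Q$, with each edge weighted by the value of $f(\cdot/L)$ at its midpoint. The proof of (9), with these weights on the two marks, gives
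$$\langle|Q_f|^2\rangle=2\,\mathbb E\sum_i\lambda_i(f)^2+O(L^{-d}).$$
For fixed $K$, uniform continuity of $f$ shows that $Q_f-L^{-d}\sum_xf(x/L)Q_x^K\to0$ uniformly. By (16), $Q_f-M^2\int f$ tends to zero in $L^2$. Since $\int f=0$, the third statement follows.

### 8.4. Absence of intermediate loops

The weight $z_T(\gamma)$ is the expectation of a local, rotation-invariant observable, namely the change in the Boltzmann weight when the local times are reduced. By (15), it converges to the corresponding weight $z^+(\gamma)$ in $\langle\cdot\rangle^+$.

By Lemmas 2.1 and 2.2, the expected number of links per vertex converges to $2d\langle\bar\phi_0\phi_e\rangle^+$. The same lemmas give the limiting contribution of the loops of length at most $K$. Consequently,
$$\lim_{K\to\infty}\lim_{L\to\infty}\mathbb E\sum_{i:\ \lambda_iL^d>K}\lambda_i=2d\Big(\langle\bar\phi_0\phi_e\rangle^+-\int_{\gamma:0\to e}z^+(\gamma)\,d\gamma\Big).\tag{17}$$
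The first statement of the theorem and Fatou's lemma show that this is at least $\nu$.

For the opposite inequality, work in a box $\Lambda$ with boundary spins $1$. Explore from $0$ with (5), in both $\langle\bar\phi_0\phi_e\rangle^+_\Lambda$ and $\langle\bar\phi_0\bar\phi_e\rangle^+_\Lambda$. A walk may now stop at the boundary, leaving the factor $\langle\phi_e\rangle$ in the first case and $\langle\bar\phi_e\rangle$ in the second. These factors are equal by reflection symmetry. Only in the first case can the walk stop at $e$. Hence
$$\langle\bar\phi_0\phi_e\rangle^+_\Lambda-\langle\bar\phi_0\bar\phi_e\rangle^+_\Lambda=\int_{\gamma:0\to e\text{ in }\Lambda}z^+_\Lambda(\gamma)\,d\gamma .$$

The model in $\Lambda$ is obtained from the model in a larger box by sending the fields outside $\Lambda$ to infinity. The derivative of $\log z_T(\gamma)$ in the field at $v$ is $\langle\cos\theta_v\rangle_{T-\gamma}-\langle\cos\theta_v\rangle_T$, which is nonpositive by (E2). Thus $z^+_\Lambda\le z^+$.

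Letting $\Lambda$ increase to $\mathbb Z^d$ shows that the right side of (17) is at most $2d\langle\phi_0\phi_e\rangle^+=\nu$. This proves the second statement and completes the proof of Theorem 1. ∎
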